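# A constant-factor policy for the stochastic joint replenishment problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the stochastic joint replenishment problem, $n$ items face random demand. Each order costs a joint setup fee plus a fee for every item it contains. We give a policy whose expected cost is at most $4+\varepsilon$ times that of any nonanticipative policy, and at most $3+\varepsilon$ times when there are no item fees. Demand may be nonstationary and arbitrarily correlated across items and time, and lead times may differ between items. The policy uses only single-item calculations and $O(n/\varepsilon)$ simulated futures per order. The guarantees hold for total and discounted cost, and for long-run average cost under i.i.d. demand.

## 1. Introduction

The stochastic joint replenishment problem (JRP) goes back to Balintfy [4]. Its dynamic program grows exponentially with the number of items. Work on it has therefore concentrated on heuristics, such as can-order and periodic policies [2], and on numerical methods [1]. We ask whether an efficiently computable policy can always come within a universal constant of the optimum.

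### Previous results

- **One item.** Levi, Pál, Roundy and Shmoys [11] and Levi and Shi [12] obtained factor 3 with a setup cost and general demand.
- **Many items.** Applying that policy to each item separately gives factor $3n$. John et al. [10] analyze such decoupled policies. For independent demands and a shared setup cost, they obtain factor $n$ from optimal single-item $(s,S)$ policies.
- **Known demand.** The deterministic finite-horizon JRP has a 1.791-approximation [5]. The online JRP with holding and backlog costs has constant-competitive algorithms [14, 3, 16]. In that model a request's costs are known before it can be served, so stock is never bought against uncertain demand.
- **A related stochastic model.** Hu [9] recently proved constant guarantees for one-warehouse multi-retailer systems with i.i.d. demand. These results assume that storage at the warehouse is no more expensive than at the retailers. They do not cover the JRP, which has no intermediate storage.

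To my knowledge, no efficient policy with a universal constant guarantee was known for the stochastic JRP, even for i.i.d. demand and no item fees.

### New results

Theorem 1 replaces the factors $n$ and $3n$ by $4+\varepsilon$, or by $3+\varepsilon$ without item fees. It makes no independence, stationarity or Markov assumption. Theorems 2 and 3 give the discounted and average-cost versions.

### Method

Our price function resembles one in the single-item analysis of Helmes, Stockbridge and Zhu [8]. They price an order from level $y$ to level $z$ as
$$c_1(y,z)+g_0(z)-g_0(y),$$
the ordering cost plus the increment of a potential for future running costs. They reach general policies by verification with this potential, and by replacing a large order with bounded orders that chase it until the two inventories meet.

We define one price function per item and evaluate it *between our level and a competitor's level*. It then serves as a verification function: whenever we buy a bounded block of an item in which the competitor is ahead, the competitor has already paid for that block.

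The new difficulty is that we do not know in which items the competitor is ahead. We repeatedly simulate the future and buy the items that would force our next order. If the competitor is ahead in those items, it has paid for our purchase. Otherwise, since simulated and true futures have the same law, it must in expectation pay a matching backlog or joint setup cost.

We also use marginal holding-cost accounting [11], randomized balancing [12], and item counters that overflow into a joint counter, as in online algorithms [6, 14, 3]. Those algorithms look ahead over requests already revealed. Lund, Phillips and Reingold [13] made a related comparison with the best nonanticipative policy for paging.

## 2. Model and main theorem

The periods are $t=1,\dots,T$, with $T\le\infty$. Information is an exogenous sequence $\xi=(\xi_1,\xi_2,\dots)$ of random elements of Polish spaces. We observe $\xi_t$ at the start of period $t$, and set $\mathcal F_t=\sigma(\xi_1,\dots,\xi_t)$.

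A *policy* is a coordinatewise nondecreasing sequence $Q(t)\in[0,\infty)^n$ with $Q(0)=0$. Each $Q(t)$ is a measurable function of $\xi_1,\dots,\xi_t$ and a random seed independent of $\xi$. The *level* $Q_i(t)$ is the total amount of item $i$ ordered through period $t$.

The joint setup cost is $K>0$ and the item setup costs are $k_i\ge0$. Holding and backlog costs are $\mathcal F_t$-measurable random continuous functions
$$H_{i,t},\,B_{i,t}:[0,\infty)\to[0,\infty).$$
We assume only that $H_{i,t}$ is nondecreasing, that $B_{i,t}$ is nonincreasing, and that
$$\mathbb E\sum_t H_{i,t}(q)<\infty\qquad\text{for all } i \text{ and } q<\infty. \tag{1}$$
The cost of a policy is
$$J(Q)=\mathbb E\sum_{t}\Big[K\mathbf 1_{\{Q(t)\ne Q(t-1)\}}+\sum_i\Big(k_i\mathbf 1_{\{Q_i(t)>Q_i(t-1)\}}+H_{i,t}(Q_i(t))+B_{i,t}(Q_i(t))\Big)\Big].$$

**The classical model is a special case.** Let item $i$ have initial inventory position $I_i$, lead time $L_i$ and integrable demands $D_{i,s}$, with unmet demand backlogged. Put $Y_{i,t}=\sum_{s\le t+L_i}D_{i,s}-I_i$. The net inventory at the end of period $t+L_i$ is $Q_i(t)-Y_{i,t}$. So take
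$$H_{i,t}(q)=h_{i,t}\,\mathbb E[(q-Y_{i,t})^+\mid\mathcal F_t],\qquad B_{i,t}(q)=b_{i,t}\,\mathbb E[(Y_{i,t}-q)^+\mid\mathcal F_t], \tag{2}$$
where $h_{i,t},b_{i,t}\ge0$ are the rates in period $t+L_i$. Costs in the first $L_i$ periods do not depend on the policy, and including them only improves the ratio.

For finite $T$, condition (1) is automatic in this model. Nonincreasing unit prices $c_{i,t}\ge0$ can be included by adding $(c_{i,t}-c_{i,t+1})q$ to $H_{i,t}(q)$, with $c_{i,T+1}=0$.

Fix an integer $N\ge1$ and define
$$w_i=\max\{k_i,K/N\},\qquad \kappa=\max_i\frac{k_i}{w_i}\le1,\qquad \delta=\frac1K\sum_i(w_i-k_i)\le\frac nN .$$

**Theorem 1.** *The policy $Q$ of Section 3 satisfies*
$$J(Q)\le(3+\kappa)(1+\delta)\,J(Q^*)$$
*for every policy $Q^*$. With $N=\lceil4n/\varepsilon\rceil$, the factor is at most $4+\varepsilon$, and at most $3+\varepsilon$ if all $k_i=0$.*

From now on we assume $H_{i,t}(0)=0$. Replacing $H_{i,t}$ by $H_{i,t}-H_{i,t}(0)$ subtracts the same finite nonnegative constant from the cost of every policy, so this case suffices.

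## 3. The policy

### 3.1 Prices and blocks

Using a regular conditional law of $\xi$ given $\mathcal F_t$, define
$$g_{i,t}(q)=\mathbb E\Big[\sum_{s\ge t}H_{i,s}(q)\,\Big|\,\mathcal F_t\Big].$$
By (1) and dominated convergence, this function is almost surely finite, continuous and nondecreasing. The *price* of moving from $y$ to $z$ is
$$P_{i,t}(y,z)=\begin{cases}w_i+g_{i,t}(z)-g_{i,t}(y),&y<z,\\ 0,&y\ge z.\end{cases}$$

Buying one *block* of item $i$ in period $t$ raises its level from $y$ to
$$y^+=\inf\{z\ge y:\ g_{i,t}(z)-g_{i,t}(y)\ge w_i\}.$$
The block has *weight* $w_i$. It increases $g_{i,t}$ by at most $w_i$, and by exactly $w_i$ if $y^+<\infty$.

If the set is empty we use the formal level $\infty$. All functions are defined there by monotone limits, and further blocks change nothing. In model (2) with positive holding rates, this happens only when an order can no longer arrive within the horizon. Such an order is simply omitted.

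For any policy and any finite $S\le T$, conditioning and exchanging the order of summation give
$$\mathbb E\sum_{t\le S}\big[g_{i,t}(Q_i(t))-g_{i,t}(Q_i(t-1))\big]=\mathbb E\sum_{s}H_{i,s}\big(Q_i(\min\{s,S\})\big). \tag{3}$$

### 3.2 The alarm

For accounting purposes, regard period $t$ as the interval $(t-1,t]$. Fix an integer $\tau\ge0$, a level vector $q$ and an information path $\omega$. If the levels stay at $q$ after period $\tau$, then along $\omega$ item $i$ accumulates backlog cost
$$\beta_i(u)=\int_\tau^uB_{i,\lceil s\rceil}(q_i)\,ds,\qquad \tau\le u\le T.$$
The *alarm* rings at the first finite time $\theta\le T$ at which
$$\sum_i(\beta_i(\theta)-w_i)^+=K.$$
If it never rings, put $\theta=T$. Split $\beta_i(\theta)$ into an absorbed part and an overflow:
$$a_i=\min\{\beta_i(\theta),w_i\},\qquad v_i=(\beta_i(\theta)-w_i)^+ .$$
We write $\theta(\tau,q,\omega)$ and $v(\tau,q,\omega)$ to show the arguments, and put
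$$|v|=\sum_iv_i=\min\Big\{K,\ \sum_i(\beta_i(T)-w_i)^+\Big\}.$$
Since backlog costs are nonincreasing in the level, $q'\le q$ implies
$$\theta(\tau,q',\omega)\le\theta(\tau,q,\omega),\qquad |v(\tau,q',\omega)|\ge|v(\tau,q,\omega)|. \tag{4}$$

### 3.3 Phases and reviews

The policy runs in *phases*, the first starting at $\tau=0$. In a phase starting at $\tau$, it keeps the levels $q=Q(\tau)$ and watches the alarm on the true path $\xi$. If the alarm never rings, the phase lasts to the end of the horizon.

Otherwise the phase ends with a *review* in period $t=\lceil\theta\rceil>\tau$. This is nonanticipative, because $B_{i,t}$ is known at the start of period $t$. Put $\rho=t-\theta\in[0,1)$. The review has three steps, and every random choice uses fresh randomness.

**Step 1 (balance).** Do the following for each item $i$. Let $y_0=q_i$, and let $y_m$ be the level after $m$ blocks. Let $\bar B$ be the piecewise linear interpolation of $m\mapsto B_{i,t}(y_m)$. Find $x_i\ge0$ such that
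$$w_ix_i=a_i+\rho\,\bar B(x_i). \tag{5}$$
There is a unique solution, since $\bar B$ is continuous, nonnegative and nonincreasing. Buy a random number $M_i\in\{\lfloor x_i\rfloor,\lceil x_i\rceil\}$ of blocks, with mean $x_i$.

**Step 2 (look ahead).** For $r=1,\dots,N$:

1. Let $q^r$ be the current level vector, including all blocks bought so far.
2. Sample a path $\omega^r$ from the conditional law of $\xi$ given $\mathcal F_t$.
3. Compute $v^r=v(t,q^r,\omega^r)$.
4. For each $i$, buy one block of item $i$ with probability $v_i^r/(Nw_i)$.

These probabilities are at most one, because $v_i^r\le K\le Nw_i$.

**Step 3 (order).** Place all the blocks as a single order. The next phase starts at $\tau=t$.

## 4. Proof of Theorem 1

Fix a competitor $Q^*$ with $J(Q^*)<\infty$. We may assume that $Q^*(t)$ is $\mathcal F_t$-measurable by adding its seed to $\xi_1$. This changes neither the costs nor the law of our policy. Let $m^*$ be the competitor's number of orders, and let $m_i^*$ be the number that contain item $i$.

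We use the following consequence of the sampling rule twice.

> **Exchange property.** Fix $t$ and $r$. Condition on $\mathcal F_t$ and on all random choices made before round $r$ of period $t$. This determines $Q^*(t)$, whether $t$ is a review period, and, if it is, $q^r$. The sampled path $\omega^r$ and the true path $\xi$ then have the same conditional law.

Attach the following quantities to each phase.

- Put $\lambda_i=w_ix_i$ if the phase ends with a review, and $\lambda_i=a_i$ otherwise.
- Put $\bar v=\frac1N\sum_r|v^r|$, using the simulations at the review that *started* the phase. For the first phase, put $\bar v=|v(0,0,\xi)|$.

Define
$$\Lambda=\sum_{\text{phases}}\sum_i\lambda_i,\qquad V=\sum_{\text{phases}}\bar v .$$
We will prove
$$J(Q)\le(3+\kappa)\,\mathbb E(\Lambda+V)\qquad\text{and}\qquad \mathbb E(\Lambda+V)\le(1+\delta)J(Q^*).$$
All summands below are nonnegative, so sums and expectations may be exchanged.

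### 4.1 The cost of the policy

**Lemma 1.** $J(Q)\le(3+\kappa)\,\mathbb E(\Lambda+V)$.

*Proof.* Write $v$ for the actual overflow of a phase. If the phase starts at a review $t$, its levels $Q(t)$ dominate every $q^r$. By (4), $|v|\le|v(t,q^r,\xi)|$ for every $r$. Averaging over $r$ and using the exchange property gives
$$\mathbb E\sum_{\text{phases}}|v|\le\mathbb EV. \tag{6}$$

*Joint setups.* A phase ending with a review has $|v|=K$. By (6), the expected joint setup cost is at most $\mathbb EV$.

*Backlog.* Consider a phase ending with a review in period $t$. Since $Q_i(t)\ge y_{M_i}\ge q_i$,
$$B_{i,t}(Q_i(t))\le(1-\rho)B_{i,t}(q_i)+\rho B_{i,t}(y_{M_i}).$$
The backlog cost of item $i$ in the phase is therefore at most $a_i+v_i+\rho B_{i,t}(y_{M_i})$. By (5), the mean of this bound over the choice of $M_i$ is $\lambda_i+v_i$. In a phase without an alarm, the cost is exactly $\lambda_i+v_i$. By (6), the expected total backlog cost is at most $\mathbb E(\Lambda+V)$.

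*Holding and item setups.* The expected total weight of blocks is at most $\mathbb E\Lambda$ for Step 1 and at most $\mathbb EV$ for Step 2. By (3), the expected holding cost is at most the expected total weight. Each order of item $i$ contains a block, and $k_i\le\kappa w_i$. These two costs together are at most $(1+\kappa)\mathbb E(\Lambda+V)$.

Adding the three bounds proves the lemma. ∎

### 4.2 The price as a verification function

Call a block of item $i$ bought in period $t$ *covered* if it starts at a level strictly below $Q_i^*(t)$. Let $U_i(S)$ be the total weight of covered blocks of item $i$ through period $S$.

**Lemma 2.** *For every finite $S\le T$,*
$$\mathbb E\Big[U_i(S)+w_i\mathbf 1_{\{Q_i(S)<Q_i^*(S)\}}\Big]\le\mathbb E\sum_{t\le S}P_{i,t}\big(Q_i^*(t-1),Q_i^*(t)\big).$$

*Proof.* Drop the index $i$. The price has three properties.

(a) If $z\le z'$, then $P_t(y,z')\le P_t(y,z)+P_t(z,z')$ for all $y$. For $y<z$, the increments of $g_t$ add. For $y\ge z$, monotonicity of $g_t$ gives $P_t(y,z')\le P_t(z,z')$.

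(b) If $y<z$, then $P_t(y^+,z)+w\le P_t(y,z)$. Indeed, if $y^+<z$, the block increases $g_t$ by exactly $w$. If $y^+\ge z$, the price falls from at least $w$ to zero. A block starting at $y\ge z$ leaves the price at zero.

(c) If $y$ and $z$ are known in period $t<T$, then $\mathbb EP_{t+1}(y,z)\le\mathbb EP_t(y,z)$. This follows from the tower property, since the omitted term $H_t(z)-H_t(y)$ is nonnegative when $y<z$.

Put
$$\Phi_t^-=P_t(Q(t-1),Q^*(t-1)),\qquad \Phi_t=P_t(Q(t),Q^*(t)).$$
In period $t$, apply (a) to the competitor's order and then (b) to each of our blocks. This gives
$$\Phi_t+U(t)-U(t-1)\le\Phi_t^-+P_t(Q^*(t-1),Q^*(t)).$$
We have $\Phi_1^-=0$, and (c) gives $\mathbb E\Phi_{t+1}^-\le\mathbb E\Phi_t$. By induction, $\mathbb E[\Phi_S+U(S)]$ is at most the right side of the lemma. Finally, $\Phi_S\ge w\mathbf 1_{\{Q(S)<Q^*(S)\}}$. ∎

Let $U^{(1)}$ and $U^{(2)}$ be the total weights of covered blocks bought in Steps 1 and 2. For finite $T$, let $e_i=w_i\mathbf 1_{\{Q_i(T)<Q_i^*(T)\}}$. For $T=\infty$, let $e_i=w_i\liminf_{S\to\infty}\mathbf 1_{\{Q_i(S)<Q_i^*(S)\}}$.

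Apply Lemma 2, and apply (3) to $Q^*$. Take $S=T$, or use Fatou's lemma if $T=\infty$. The result is
$$\mathbb E\Big[U^{(1)}+U^{(2)}+\sum_ie_i\Big]\le\mathbb E\Big[\sum_iw_im_i^*+\sum_{i,t}H_{i,t}(Q_i^*(t))\Big]. \tag{7}$$

### 4.3 Splitting the competitor's backlog cost

Consider one of our phases, with start $\tau$ and actual value $\theta$. Define
$$\beta_i^*=\int_\tau^\theta B_{i,\lceil s\rceil}\big(Q_i^*(\lceil s\rceil)\big)\,ds,\qquad a_i^*=\min\{\beta_i^*,w_i\},\qquad v_i^*=(\beta_i^*-w_i)^+ .$$
Put $d_i^*=\rho B_{i,t}(Q_i^*(t))$ if the phase ends with a review in period $t$, and $d_i^*=0$ otherwise. The phases partition the periods, so
$$\sum_{\text{phases}}\sum_i(a_i^*+d_i^*+v_i^*)=\sum_{i,t}B_{i,t}(Q_i^*(t)). \tag{8}$$
Lemma 3 uses only the parts $a_i^*$ and $d_i^*$. Lemma 4 uses only $v_i^*$.

**Lemma 3.**
$$\mathbb E\Lambda\le\mathbb E\Big[U^{(1)}+\sum_ie_i+\sum_{\text{phases}}\sum_i(a_i^*+d_i^*)\Big].$$

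*Proof.* Fix an item $i$ and a phase ending with a review in period $t$. Let $u$ be the mean, over the choice of $M_i$, of the covered weight of item $i$ bought in Step 1. We claim that
$$\lambda_i\le u+a_i^*+d_i^*. \tag{9}$$
Put $m=\lfloor x_i\rfloor$ and $z=Q_i^*(t)$.

If $z>y_m$, every block that Step 1 can buy is covered. Then $u=w_ix_i=\lambda_i$.

Suppose instead that $z\le y_m$. Then
$$d_i^*\ge\rho B_{i,t}(y_m)\ge\rho\,\bar B(x_i),$$
so by (5) it suffices to show that $a_i\le u+a_i^*$. There are two cases.

- If $z\le y_0$, the competitor's level is at most $q_i$ throughout the phase. Hence $a_i^*\ge a_i$.
- If $z>y_0$, then $m\ge1$. The first block is certainly bought, and it is covered. Hence $u\ge w_i\ge a_i$.

This proves (9).

There is at most one phase without an alarm, and in it $\lambda_i=a_i$. If the competitor's level never exceeds $q_i$ in that phase, then $a_i\le a_i^*$. Otherwise the competitor stays ahead from some period on, so $a_i\le w_i=e_i$.

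Sum over items and phases and take expectations. ∎

**Lemma 4.**
$$\mathbb EV\le\mathbb E\Big[U^{(2)}+Km^*+\sum_{\text{phases}}\sum_iv_i^*\Big].$$

*Proof.* A phase starting at $\tau$ consists of the periods after $\tau$, up to and including the next review if there is one. Define
$$W=K\,\mathbf 1_{\{Q^*\text{ orders in a period of the phase}\}}+\sum_iv_i^* .$$
We first show that, on every path and for every vector $q'\le Q(\tau)$,
$$\sum_{i:\ q_i'\ge Q_i^*(\tau)}v_i(\tau,q',\xi)\le W. \tag{10}$$

If the competitor orders during the phase, (10) holds because its left side is at most $K$.

Otherwise the competitor's levels equal $Q^*(\tau)$ throughout the phase. By (4), $\theta'=\theta(\tau,q',\xi)$ is at most the actual value $\theta$. So for each $i$ in the sum,
$$\int_\tau^{\theta'}B_{i,\lceil s\rceil}(q_i')\,ds\le\int_\tau^{\theta}B_{i,\lceil s\rceil}(Q_i^*(\tau))\,ds=\beta_i^* .$$
Hence $v_i(\tau,q',\xi)\le v_i^*$, which proves (10).

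For the first phase, $Q(0)=Q^*(0)=0$, and (10) gives $\bar v\le W$.

Now let $A_t$ be the event that $t$ is a review period. On $A_t$, let $W_t$ be the value of $W$ for the phase starting at $t$. In round $r$, split
$$|v^r|=\sum_{i:\ q_i^r<Q_i^*(t)}v_i^r+\sum_{i:\ q_i^r\ge Q_i^*(t)}v_i^r .$$
The first sum, divided by $N$, is exactly the conditional mean of the covered weight bought in that round. For the second sum, the exchange property gives
$$\mathbb E\Big[\mathbf 1_{A_t}\sum_{i:\ q_i^r\ge Q_i^*(t)}v_i(t,q^r,\omega^r)\Big]=\mathbb E\Big[\mathbf 1_{A_t}\sum_{i:\ q_i^r\ge Q_i^*(t)}v_i(t,q^r,\xi)\Big]\le\mathbb E[\mathbf 1_{A_t}W_t].$$
The last step is (10) with $q'=q^r\le Q(t)$. Since (10) holds on every path, it does not matter that $W_t$ depends on this and later rounds.

Averaging over $r$ and summing over $t$ gives
$$\mathbb EV\le\mathbb EU^{(2)}+\mathbb E\sum_{\text{phases}}W.$$
Each order of the competitor lies in exactly one phase, so the lemma follows. ∎

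### 4.4 Conclusion

Add Lemmas 3 and 4, and substitute (7) and (8):
$$\mathbb E(\Lambda+V)\le\mathbb E\Big[Km^*+\sum_iw_im_i^*+\sum_{i,t}(H_{i,t}+B_{i,t})(Q_i^*(t))\Big]=J(Q^*)+\sum_i(w_i-k_i)\,\mathbb Em_i^* .$$
Since $m_i^*\le m^*$, the last sum is at most $\delta K\,\mathbb Em^*\le\delta J(Q^*)$. Together with Lemma 1, this proves Theorem 1. ∎

## 5. Discounted and average costs

### 5.1 Discounted cost

**Theorem 2.** *Weight the costs of period $t$ by $\alpha^{t-1}$, where $0<\alpha<1$, and assume (1) with these weights. Then a version of the policy has discounted cost at most $(3+\kappa)(1+\delta)$ times that of every policy.*

*Proof.* Introduce an independent lifetime $\zeta$ with $\mathbb P(\zeta\ge t)=\alpha^{t-1}$. Reveal $\mathbf 1_{\{\zeta\ge t\}}$ in period $t$, and multiply $H_{i,t}$ and $B_{i,t}$ by this indicator. The resulting undiscounted instance satisfies (1).

Any competitor for the discounted problem, stopped after period $\zeta$, has expected total cost in the new instance equal to its discounted cost.

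Our policy for the new instance never orders after period $\zeta$, because an alarm can ring only in a period with positive backlog cost. To use it in the discounted problem, report in every period $t$ that $\zeta\ge t$. The two runs agree through period $t$ on the event $\{\zeta\ge t\}$, so by independence their costs are equal. Now apply Theorem 1. ∎

For $T=\infty$, a constant unit price $c_i$ is included by adding $(1-\alpha)c_iq$ to $H_{i,t}(q)$. Theorem 2 therefore gives factor $3+\varepsilon$, in every dimension, for the discrete-time model studied numerically in [1].

### 5.2 Long-run average cost

Consider model (2) with $T=\infty$ and constant rates $h_i,b_i>0$. Let the demand vectors be nonnegative and i.i.d. over time, with means $0<\mu_i<\infty$. Items may be dependent within a period, and the information consists of past demands.

Let $J_S$ denote expected cost through period $S$, and let $\bar J=\limsup_{S\to\infty}J_S/S$.

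**Theorem 3.** *The policy $Q$ of Section 3 satisfies $\bar J(Q)\le(3+\kappa)(1+\delta)\,\bar J(Q^*)$ for every policy $Q^*$.*

*Proof.* Write $D_i[m]=D_{i,1}+\dots+D_{i,m}$ and
$$\Gamma_i(z)=h_i\sum_{m\ge1}\mathbb E(z-D_i[m])^+ .$$
This is finite, because $\mathbb P(D_i[m]<z)\le e^z(\mathbb Ee^{-D_{i,1}})^m$. In particular (1) holds, so the policy is defined. The normalization $H_{i,t}(0)=0$ changes $J_S$ by a bounded amount and does not affect $\bar J$.

*Step A: cutting off the proof at period $S$.* Call a phase *closed* if it ends with a review in a period at most $S$. Exactly one other phase starts at some $\tau\le S$; call it *open*. Restrict $\Lambda$ to the closed phases, and restrict $V$ to the closed phases and the open one. Denote the results by $\Lambda_S$ and $V_S$.

The backlog cost of the open phase through period $S$ is at most $\sum_iw_i+|v|$. The rest of the proof of Lemma 1 is unchanged, so
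$$J_S(Q)\le(3+\kappa)\,\mathbb E(\Lambda_S+V_S)+\sum_iw_i .$$

To bound the right side, sum (9) over the closed phases. In the proof of Lemma 4, replace $W$ by $K$ for the open phase, which preserves (10). These bounds involve only blocks and competitor costs from periods at most $S$. Lemma 2 and (3) then give
$$\mathbb E(\Lambda_S+V_S)\le(1+\delta)J_S(Q^*)+K+\sum_i\mathbb E\sum_{s>S}H_{i,s}(Q_i^*(S)).$$

Let $X_i^*(t)=I_i+Q_i^*(t)-D_i[t-1]$ be the competitor's inventory position after ordering. If all these positions are bounded above by a constant $z$, the last term is at most $\sum_i\Gamma_i(z)$. Dividing by $S$ proves the theorem for such competitors.

*Step B: bounded positions suffice.* We use the chasing comparison of [8]; see also [7]. In model (2), the inventory cost of item $i$ in a period is a fixed function $f_i$ of its position. This function is convex and tends to infinity in both directions. Let $y_i$ minimize it, and choose $z$ larger than all $I_i$ and $y_i$.

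Given any $Q^*$, define a policy $\tilde Q$ with positions $\tilde X$ as follows. *Update* item $i$ in period $t$ if $Q^*$ orders it, or if its position under $\tilde Q$ has fallen below $y_i$. An update raises the position to $\min\{z,X_i^*(t)\}$. By induction $\tilde X_i\le\min\{z,X_i^*\}$, so the order quantities are nonnegative.

After each period's order, either $\tilde X_i=X_i^*$ or $y_i\le\tilde X_i\le X_i^*$. Hence $f_i(\tilde X_i)\le f_i(X_i^*)$.

Suppose that $\tilde Q$ orders item $i$ in a period in which $Q^*$ does not. The gap $X_i^*-\tilde X_i$ was then positive. This gap starts at zero and changes only at updates. So the previous update left a positive gap, and therefore set $\tilde X_i=z$. Demand since that update exceeds $z-y_i$.

These stretches of demand are disjoint for different extra orders. There are thus at most $D_i[S]/(z-y_i)$ extra orders of item $i$ through period $S$, and
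$$\bar J(\tilde Q)\le\bar J(Q^*)+\sum_i\frac{(K+k_i)\mu_i}{z-y_i}.$$
Apply Step A to $\tilde Q$ and let $z\to\infty$. ∎

## 6. Computation and limits

**Running time.** Let $T$ be finite. Like the single-item policies of [11, 12], our policy evaluates $B_{i,t}$ and evaluates and inverts the monotone function $g_{i,t}$. It also needs to sample future information from its conditional law.

A period without a review uses $n$ evaluations. In Step 1, the level $y_m$ is obtained by one inversion at the value $g_{i,t}(y_0)+mw_i$. Since $x_i\le1+B_{i,t}(q_i)/w_i$, binary search on $m$ solves (5) with logarithmically many inversions and evaluations. Step 2 uses $N$ sampled paths, $O(nNT)$ evaluations and at most $nN$ inversions. Locating an alarm within a period means solving a piecewise linear equation with at most $n$ breakpoints.

For example, suppose demands take values in $\{0,\dots,d\}$ and are modulated by an observed Markov chain with $m$ states. Suppose also that in each state the demand vector can be sampled and has given marginals. Then $B_{i,t}$ and $g_{i,t}$ are piecewise linear and are computed by single-item convolutions. The number of arithmetic operations is polynomial in $n$, $T$, the lead times, $m$, $d$, $1/\varepsilon$ and the encoding length of the data.

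**Integer orders.** If demands and initial positions are integers, the functions in (2) are linear between consecutive integers. Draw one uniform $u\in[0,1)$ and replace every $Q_i(t)$ by $\lfloor Q_i(t)+u\rfloor$. This preserves expected inventory costs and creates no new order. All the guarantees therefore hold with integer quantities.

**Some constant loss is unavoidable.** The general model of Section 2 contains the JRP with deadlines, which is APX-hard [15]. In that problem each item has a list of time intervals, each interval must contain an order of that item, and the total setup cost is minimized.

To see the inclusion, delete duplicate intervals and any interval that contains another of the same item. Let $O_i(t)$ and $E_i(t)$ count the remaining intervals that start and end, respectively, by period $t$. For large $R$, put
$$H_{i,t}(q)=R\,(q-O_i(t))^+,\qquad B_{i,t}(q)=R\,(E_i(t)-q)^+ .$$
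A feasible schedule pays no inventory cost if each order raises the level to $O_i(t)$. A schedule that misses the $j$th interval keeps some level $q$ across it, and pays at least $R[(q-j+1)^++(j-q)^+]\ge R$. So the general model has no polynomial-time approximation scheme unless $\mathrm{NP}=\mathrm{RP}$.

We do not claim that the constants 4 and 3 are optimal. For one item, our result does not improve on [12].
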